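\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage{hyperref}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\olam}{\overline{\lambda}}

\title[Integral finiteness for skein modules]{An integral finiteness theorem for Kauffman bracket skein modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $R$ be the ring obtained from $\Z[A^{\pm1}]$ by inverting the elements $A^k-1$. We prove that, with coefficients in $R$, the Kauffman bracket skein module of a compact oriented $3$-manifold is finitely generated over the skein algebra of the boundary. Given a pants decomposition of the boundary, we also prove finite generation after localizing at any prime ideal of the polynomial ring on the pants curves; the zero ideal gives the finiteness theorem of Belletti and Detcherry. The proof uses normal surfaces. As corollaries, the skein module of a closed manifold has its generic dimension at all but finitely many parameters that are not roots of unity, and Detcherry's strong finiteness conjecture holds whenever the boundary consists of tori.
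\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Context and statements of the main results}

The Kauffman bracket skein module $\Sk(M)$ of a compact oriented $3$-manifold, due to Przytycki \cite{Prz91} and Turaev \cite{Tur88}, is a module over $\Lambda=\Z[A^{\pm1}]$ spanned by the framed links in $M$. For a commutative $\Lambda$-algebra $B$ we write $\Sk(M,B)=\Sk(M)\otimes_\Lambda B$, and we write $\Sk_\zeta(M)$ when $B$ is a field in which $A=\zeta$. The module $\Sk(M)$ can be large even when $M$ is closed. For instance, Hoste and Przytycki \cite{HP95} showed that
\begin{equation}\label{eq:HP}
\Sk(S^1\times S^2)\cong\Lambda\oplus\bigoplus_{k\geq1}\Lambda/(1-A^{2k+4}).
\end{equation}
Witten conjectured that $\Sk(M,\Q(A))$ is nevertheless finite dimensional for closed $M$, and Detcherry \cite{Det21} proposed several versions of the conjecture for manifolds with boundary.

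The first general finiteness theorem is due to Gunningham, Jordan and Safronov \cite{GJS23}. Three later results cover manifolds with boundary, and each of them contains Witten's conjecture. Here a \emph{pants decomposition} is a maximal family $\olam=(\lambda_1,\dots,\lambda_m)$ of disjoint, essential, pairwise non-parallel simple closed curves.
\begin{itemize}
\item Belletti and Detcherry \cite[Theorem 1.2]{BD25} proved that for a pants decomposition $\olam$ of $\partial M$, the space $\Sk(M)\otimes_{\Lambda[\olam]}\Q(A,\olam)$ is finite dimensional over $\Q(A,\olam)$.
\item Jordan and Romaidis \cite[Theorem 1.1]{JR25} proved that for generic $A$ the skein module is finitely generated over the skein algebra of $\partial M$. They conjectured that this remains true whenever $A$ is not a root of unity.
\item Belletti \cite{Bel26} recently gave an explicit bound for the dimension in the first result. His argument also applies over $\C(\olam)$ when $A$ is a complex number that is not a root of unity.
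\end{itemize}

All these results have a field of coefficients, and finiteness over fields says little about the module itself. For example, the complex specializations of $\bigoplus_{j\geq2}\Lambda/(A-j)$ all have dimension at most one, but the dimension jumps at infinitely many points. In this paper we prove finite generation after inverting only an explicit family of elements.

\begin{definition}\label{def:b}
A compact subsurface $F\subseteq\partial M$ is \emph{large} if each component of the closure of $\partial M\setminus F$ is a pair of pants or an annulus. Let $\ell_1,\dots,\ell_n$ be the boundary curves of $F$; they are central elements of the skein algebra $\Sk(F)$. For $a\in\N^n$ and $k\in\Z$ put
$$b_{a,k}=\prod_{s\in\{\pm1\}^n}\left(A^k-x_1^{s_1a_1}\cdots x_n^{s_na_n}\right),\qquad\text{where }\ell_j=x_j+x_j^{-1}.$$
This expression is invariant under each $x_j\mapsto x_j^{-1}$. It is therefore a polynomial in $\ell_1,\dots,\ell_n$ over $\Lambda$, and we view it in the center of $\Sk(F)$. When $n=0$ it equals $A^k-1$.
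\end{definition}

Our main theorem is the following.

\begin{theorem}\label{thm:main}
Let $M$ be a compact oriented $3$-manifold and let $F\subseteq\partial M$ be a large subsurface. There is a finite set $\mathcal{A}\subset\N^n$ with the following property. For any $k_0\geq1$, let $\mathfrak{S}$ be the multiplicative set generated by the $b_{a,k}$ with $a\in\mathcal{A}$ and $k\geq k_0$. Then $\mathfrak{S}^{-1}\Sk(M)$ is a finitely generated $\mathfrak{S}^{-1}\Sk(F)$-module.
\end{theorem}

The two extreme choices of $F$ are the whole boundary and a neighborhood of a pants decomposition. To state what they give, let
$$R=\Z[A^{\pm1}]\left[(A^k-1)^{-1}:k\geq1\right].$$

\begin{theorem}\label{thm:cases}
Let $M$ be a compact oriented $3$-manifold.
\begin{enumerate}
\item $\Sk(M,R)$ is finitely generated over $\Sk(\partial M,R)$. In particular, it is a finitely generated $R$-module when $M$ is closed.
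\item Let $\olam$ be a pants decomposition of $\partial M$. For every prime ideal $\mathfrak{p}$ of $R[\olam]$, the localization $\Sk(M,R)_{\mathfrak p}$ is finitely generated over $R[\olam]_{\mathfrak p}$.
\end{enumerate}
\end{theorem}

\begin{remark}
The theorem of \cite{BD25} is the case $\mathfrak p=0$ of (2). The finiteness statements of \cite{Bel26}, though not the numerical bounds, follow by taking for $\mathfrak p$ the kernel of $R[\olam]\to\C(\olam)$. Part (1) contains the $SL_2$ case of \cite[Theorem 1.1]{JR25}. It also proves, for $SL_2$, the part of \cite[Conjecture 1]{JR25} which extends that theorem to all parameters that are not roots of unity.
\end{remark}

\begin{remark}
The ring $R$ is optimal, as Corollary \ref{cor:closed} will show. Some localization is also needed in (2). If $M$ is a solid torus and $\lambda_1$ is its meridian, then $\lambda_1$ has infinitely many eigenvalues $-A^{2j+2}-A^{-2j-2}$ and its eigenvectors span $\Sk(M,R)$. So this module is not finitely generated over $R[\lambda_1]$.
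\end{remark}

\subsection{Outline of the proof and comparison with earlier work}

The proofs in \cite{GJS23,BD25,JR25,Bel26} start from a Heegaard splitting. In \cite{BD25} and \cite{Bel26} the decisive step is a count of dimensions, which shows that relations exist but does not identify their leading coefficients. We start from a triangulation and construct each relation directly. No result of those four papers is used.

Let $E$ be the set of edges of the triangulation. For $c\in\N^E$, let $N_c$ be the span of the links that run $c_e$ times along each edge $e$ and otherwise stay in a collar of $F$. Each $N_c$ is finitely generated over $\Sk(F)$ (Section \ref{sec:collar}). We want to rewrite $N_c$, for large $c$, in terms of the $N_{c'}$ with $c'$ of smaller Euclidean norm.

One can slide a strand across a face, or apply the Kauffman relation to two strands in a tetrahedron. We show in Section \ref{sec:moves} that one of these moves lowers the norm, unless the direction of $c$ is close to that of the edge weights of a normal surface.

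Section \ref{sec:normal} treats a normal surface $S$ with edge weights $u$. Each quadrilateral of $S$ gives a move, and the link comes back to itself, up to a braid in the collar, once all these moves have been made. Modulo lower terms, the braid acts as $\pm A^{k\pm2\langle u,c\rangle}$ times a monomial in the variables $x_j$ attached to $\partial S$. Here $k$ does not depend on $c$, and $\langle u,c\rangle$ is the number of points where the link meets $S$. This produces the polynomials $b_{a,k}$. A compactness argument finishes the proof in Section \ref{sec:final}.

Several ingredients have a history. The use of the Euclidean norm, together with compactness of the sphere of directions, is borrowed from Bieri and Strebel \cite{BS80}. When $S$ is a sphere, our relation is of the kind that produces the torsion in \eqref{eq:HP}. The cycle of moves closes up by Tollefson's $Q$-matching equations \cite{Tol98}, and the calculation in Lemma \ref{lem:chain} is close to the combinatorics of Neumann and Zagier \cite{NZ85}. Normal surfaces describe degenerations of characters in the classical setting \cite{Til12}, and triangulations were applied to skein modules of $3$-manifolds in \cite{GY24,PP24}. Quotients of surface braid groups in which half twists are central are studied in \cite{BPS21}. Finally, the $b_{a,k}$ play the role of Bernstein--Sato polynomials; compare \cite{Sab93}.

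\subsection{Corollaries of the main theorem}

According to \cite[Remark 1.2]{Jor24}, the dimension of $\Sk_\zeta(M)$ for closed $M$ is expected to be finite and independent of $\zeta$ away from roots of unity. Finiteness is proved in \cite{Bel26}, where independence is left open \cite[Remark 1.3]{Bel26}. We obtain independence up to finitely many exceptions.

\begin{corollary}\label{cor:closed}
Let $M$ be a closed oriented $3$-manifold and let $d=\dim\Sk(M,\Q(A))$.
\begin{enumerate}
\item There are finitely many non-zero $f_1,\dots,f_r\in\Z[A]$ such that
$$\Sk(M,R)\cong R^d\oplus R/(f_1)\oplus\dots\oplus R/(f_r).$$
\item $\dim_\C\Sk_\zeta(M)=d$ for all but finitely many $\zeta\in\C^*$ that are not roots of unity.
\end{enumerate}
Moreover, for a commutative $\Lambda$-algebra $B$, the $B$-module $\Sk(M,B)$ is finitely generated for every closed $M$ if and only if all the $A^k-1$, $k\geq1$, are invertible in $B$.
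\end{corollary}

For manifolds with boundary, the pants curves no longer have to take generic values.

\begin{corollary}\label{cor:fibers}
Let $\olam$ be a pants decomposition of $\partial M$, let $\mathbb K$ be a field and let $\zeta\in\mathbb K^*$ have infinite order. For all $z_1,\dots,z_m\in\mathbb K$, the space
$\Sk_\zeta(M)/\sum_i(\lambda_i-z_i)\Sk_\zeta(M)$
is finite dimensional.
\end{corollary}

When the boundary consists of tori, a good choice of curves removes the localization at $\mathfrak p$ altogether.

\begin{corollary}\label{cor:tori}
Suppose that $\partial M$ is a union of tori $T_1,\dots,T_m$, and let $R'=R[\frac12]$. There are essential simple closed curves $\lambda_i\subset T_i$ such that $\Sk(M,R')$ is finitely generated over $R'[\lambda_1,\dots,\lambda_m]$.
\end{corollary}

Extending scalars to $\Q(A)$ proves the strong finiteness conjecture \cite[Conjecture 3.3]{Det21} for these manifolds, and in particular for all link exteriors. A single subsurface suffices. The conjecture had been verified for torus knots \cite{Mar10}, two-bridge knots and links \cite{Le06,LT14} and some Seifert manifolds \cite{AF22,BD24}. For one torus and coefficients in $\Q(A)$, it can also be deduced from \cite{BD25,JR25} by the Newton polygon argument of \cite{Det21}. The obstacle to using that argument with several tori is described in \cite[Section 5]{Det21}.

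Some questions remain open. We do not know whether the torsion summands in Corollary \ref{cor:closed} can be non-zero. We do not prove the strong finiteness conjecture for boundary of higher genus, nor the holonomicity part of \cite[Conjecture 1]{JR25}.

\section{Conventions and definitions}

\subsection{Skein modules}

The Kauffman relations are $L_\times=AL_0+A^{-1}L_\infty$ and $L\sqcup\bigcirc=(-A^2-A^{-2})L$. We call the first one the \emph{crossing relation}. Removing an open ball from $M$ does not change $\Sk(M)$ \cite{Prz99}. Adding a disk or a sphere to a surface, as a new component, does not change its skein algebra.

Let $F$ be a compact oriented surface. Let $p$ be a finite set of interior points of $F$, each framed by a non-zero tangent vector. We denote by $W(p)$ the skein module of framed tangles in $F\times[0,1]$ with boundary $p\times\{0\}$. The algebra $\Sk(F)$ acts on it by stacking on top. A framed braid $\beta$ in $F$ from $p$ to $p'$, attached at the bottom, gives an isomorphism of $\Sk(F)$-modules $\beta:W(p)\to W(p')$.

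An \emph{arc} is an embedded arc $\gamma\subset F$ that meets $p$ exactly in its two endpoints. A tangle has a \emph{cap along $\gamma$} if one of its components, together with $\gamma\times\{0\}$, bounds a disk whose interior misses the tangle. Let $W_\gamma\subseteq W(p)$ be the span of these tangles. We use the following immediate facts.
\begin{itemize}
\item[(W1)] $\beta W_\gamma=W_{\beta(\gamma)}$, where $\beta(\gamma)$ is the image of $\gamma$ under an isotopy of $F$ extending $\beta$.
\item[(W2)] A full twist of the framing at one point acts by $-A^{\pm3}$. The half twist along $\gamma$, with the blackboard framing, acts on $W(p)/W_\gamma$ by $A^{\pm1}$, where the sign depends only on the direction of the twist. Hence a half twist with any framing acts on $W(p)/W_\gamma$ by a scalar $\pm A^k$ that does not depend on the other points of $p$.
\end{itemize}

\subsection{Triangulations}\label{sec:triang}

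A truncated tetrahedron is bounded by four \emph{triangles} and four hexagons, which we call its \emph{faces}. Its \emph{edges} are the six edges along which two faces meet. The edges of the triangles are called \emph{sides}. Thus a side lies in a face and joins the ends of two edges of that face.

\begin{lemma}\label{lem:triang}
Suppose that the closure $P$ of $\partial M\setminus F$ is a union of pairs of pants. After removing finitely many balls from $M$ and adding the new boundary spheres to $F$, we can obtain $M$ by gluing truncated tetrahedra along faces, in such a way that:
\begin{itemize}
\item[(T1)] the triangles tile $F$;
\item[(T2)] each component of $P$ consists of two faces glued along three edges, one between each two of its boundary curves;
\item[(T3)] the six edges of each tetrahedron are distinct in $M$.
\end{itemize}
\end{lemma}

\begin{proof}
Cut each pair of pants into two hexagons by three seams. Take a simplicial triangulation of $M$ in which $F$ and the seams are subcomplexes, and attach a cone to each component of $F$. Each pair of pants now extends to a sphere with three marked cone points, which may be identified with each other in the complex. The seams extend to the marked points and cut this sphere into two subdivided triangles.

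Attach to each such sphere a collar that is pinched at the marked points. Over each extended seam the collar contains a bigon, whose outer boundary we declare to be a single edge. Over each of the two triangles it contains a ball, whose outer boundary we declare to be a single triangle. Triangulate the bigons, and then the balls, by coning from interior points.

Every tetrahedron of the resulting complex has six distinct edges, and every vertex other than the cone points is an interior vertex whose link is a sphere. Truncating all vertices gives $M$ with a collar attached along $P$ and with some balls removed, and (T1)--(T3) hold.
\end{proof}

We fix such a triangulation in Sections \ref{sec:moves} and \ref{sec:normal}, and denote its set of edges by $E$. To make all edges interior, attach a collar $P\times[0,1]$ to the union of the tetrahedra, and call the result $M_0$. We count $\partial P\times[0,1]$ as part of $F$. Then $F$ is the union of the triangles and of one annulus $\Omega_j$ along each boundary curve $\ell_j$. The other boundary circle of $\Omega_j$ consists of two sides. Finally we identify
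$$M=M_0\cup(F\times[0,1]),$$
where $F\times\{0\}$ is glued to $F\subseteq\partial M_0$.

Choose disjoint thin \emph{tubes} $D_e\times e\subset M_0$ around the edges, where $D_e$ is a disk. If $v$ is an end of $e$, the tube meets $F$ in a disk $D_v$ around $v$, which is identified with $D_e$. The two ends of $e$ induce opposite orientations on $D_e$. The faces containing $e$ cut $D_e$ into sectors. We also fix a smaller concentric disk $D'_e\subset D_e$, the \emph{core}, and write $D'_v$ for its copy in $D_v$.

\section{The skein module of a collar}\label{sec:collar}

This section contains four lemmas on the modules $W(p)$. The first uses a standard leading term argument; compare \cite{PS19}.

\begin{lemma}\label{lem:fg}
$W(p)$ is a finitely generated $\Sk(F)$-module.
\end{lemma}

\begin{proof}
We may assume that $F$ is connected. We may also assume that it has boundary, since a tangle can be isotoped off a fiber of $F\times[0,1]$. Move the points of $p$ to $\partial F$, so that $W(p)$ is spanned by crossingless diagrams in $F$ ending at $p$. Write $F$ as a thickened uni-trivalent graph in which each point of $p$ is a univalent vertex, adding further legs if necessary.

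Take a diagram with no trivial circles that meets the co-cores of the edges minimally. It is determined by the vector $\nu$ that counts its arcs at the three corners of each trivalent vertex. The vector $\nu$ is a non-negative integral solution of a linear system: the counts agree along each inner edge, and each leg carries one strand or none, according to whether it ends in $p$. Conversely every solution $\nu$ defines a diagram $\psi_\nu$.

If $\nu'\leq\nu$ are two solutions, then $\nu-\nu'$ defines a multicurve $\psi_{\nu-\nu'}\in\Sk(F)$. Over each trivalent vertex, the product $\psi_{\nu-\nu'}\cdot\psi_{\nu'}$ consists of three bundles of parallel arcs. So it differs from $\psi_\nu$ only by a braid along each edge. Resolving these braids gives a unit multiple of $\psi_\nu$, plus diagrams with fewer intersections with the co-cores. By induction, $W(p)$ is generated by the $\psi_\nu$ with $\nu$ minimal. There are finitely many of these by Dickson's lemma.
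\end{proof}

For the second lemma, let $U_1\subseteq F$ be a union of disjoint disks and of bands, each band joining two distinct disks. An arc in $U_1$ is \emph{short} if it lies in one disk, or if it passes from one disk to another by crossing a single band once.

\begin{lemma}\label{lem:short}
Suppose that $p\cap U_1$ lies in the disks, with at least two points in each disk. Then for every arc $\gamma\subset U_1$, the module $W_\gamma$ is contained in
$$W_{\mathrm{sh}}(p)=\sum_{\gamma'\text{ short}}W_{\gamma'}.$$
\end{lemma}

\begin{proof}
First consider any configuration $p$ with at least one point in each disk and none in the bands. Choose in each disk a chain of arcs that forms an embedded path through all its points. For each band choose one short arc crossing it. We claim that the sum $W_0$ of the $W_{\gamma'}$ over this finite list equals $W_{\mathrm{sh}}(p)$.

By (W2), the half twists along the listed arcs preserve $W_0$. So the braid groups of the disks preserve $W_0$. These groups act transitively on the isotopy classes of arcs in a given disk, and on those of short arcs crossing a given band. The claim follows from (W1).

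Now let $\beta:p\to p'$ move one point $z$ along an embedded path $\eta$, which goes from a disk across one band to another disk. Assume that every disk contains a point other than $z$. We can choose the list above disjoint from $\eta$, except for the first arc of one chain, which starts at $z$ and meets $\eta$ only there. The braid $\beta$ prolongs this arc by $\eta$, which leaves it short, and it fixes the other arcs. Thus $\beta W_{\mathrm{sh}}(p)\subseteq W_{\mathrm{sh}}(p')$. By symmetry equality holds.

Finally let $\gamma$ be any arc in $U_1$, and slide one of its endpoints along $\gamma$, one band at a time, until the arc is short. Only one point moves, so each step is a braid of the kind just considered. The lemma follows from (W1).
\end{proof}

\begin{lemma}\label{lem:boundary}
Let $\ell$ be a boundary curve of $F$. Let $X$ be a braid that carries one point of $p$ along a path to a thin collar of $\ell$, then once around $\ell$ with its framing parallel to $\ell$, and then back along the same path. For a suitable sign, $Y=A^{\pm1}X$ satisfies $Y+Y^{-1}=\ell$ as an operator on $W(p)$.
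\end{lemma}

\begin{proof}
After conjugating by the path, we may assume that the point lies in the thin collar. Slide the curve $\ell\times\{1\}$ down the wall $\ell\times[0,1]$, until it passes in front of the strand leaving that point. The projection to the wall has one crossing, and its two smoothings are $X$ and $X^{-1}$.
\end{proof}

\begin{lemma}\label{lem:kernel}
Let $V$ be a compact oriented surface with at least two marked points in each component, and let $\mathcal B$ be its framed braid group. Consider the homomorphism $\mathcal B\to H_1(V,\Z)$ that adds up the paths of all the points. Its kernel is generated by half twists and twists of framings.
\end{lemma}

\begin{proof}
We may forget the framings and assume that $V$ is connected and open, with $m\geq2$ marked points. Give $V$ a complex structure. The unordered configuration space is the complement of the discriminant in the complex manifold $\mathrm{Sym}^mV$. The kernel of $\mathcal B\to\pi_1(\mathrm{Sym}^mV)$ is generated by the meridians of the discriminant, which are the half twists. For $m\geq2$ we have $\pi_1(\mathrm{Sym}^mV)=H_1(V,\Z)$.
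\end{proof}

\section{Moves on standard tangles}\label{sec:moves}

We return to the setting of Section \ref{sec:triang}. Let $\tau\subset M_0$ be a framed tangle with endpoints $p\subset F$. Gluing defines an $\Sk(F)$-linear map
$$[\tau,\cdot\,]:W(p)\longrightarrow\Sk(M).$$
If an isotopy takes $\tau$ to $\tau'$ and moves the endpoints along a framed braid $\beta$, then
\begin{equation}\label{eq:isotopy}
[\tau,\xi]=[\tau',\beta\xi]\qquad\text{for all }\xi\in W(p).
\end{equation}

\begin{definition}
A \emph{standard tangle of degree $c\in\N^E$} consists of $c_e$ straight strands $\{*\}\times e$ in each tube $D_e\times e$, all framed by the same constant vector in that tube. We put $N_c=[\tau,W(p)]$ for such a tangle $\tau$. By \eqref{eq:isotopy} this depends only on $c$. For $c\in\Z^E\setminus\N^E$ we put $N_c=0$.
\end{definition}

Each $N_c$ is finitely generated over $\Sk(F)$ by Lemma \ref{lem:fg}. Up to a collar, $M$ is obtained from the union of $F\times[0,1]$ and the tubes by attaching $2$-handles and $3$-handles. Any link can be pushed off these handles and made straight in the tubes. Hence
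$$\Sk(M)=\sum_{c\in\N^E}N_c.$$

Let $\delta_e$ be the basis vector of $\Z^E$ corresponding to $e$. Each tetrahedron has three pairs $\{e,e'\}$ of opposite edges. We write $\pi_1,\pi_2,\pi_3$, in any order, for the three vectors $\delta_e+\delta_{e'}$.

\begin{lemma}\label{lem:moves}
Let $c\in\N^E$.
\begin{enumerate}
\item If $e,e',e''$ are the edges of a face and $c_e\geq1$, then $N_c\subseteq N_{c-\delta_e+\delta_{e'}+\delta_{e''}}$.
\item If $c-\pi_1\in\N^E$, then $N_c\subseteq N_{c-\pi_1+\pi_2}+N_{c-\pi_1+\pi_3}$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), slide one strand across the face. For (2), choose a point in each triangle of the tetrahedron. Each pair of opposite edges is parallel to a tangle with two strands and these four endpoints. Up to framing, the three tangles are the three terms of the crossing relation, so each is a combination of the other two with unit coefficients. Move two strands from their tubes into the tetrahedron, apply the relation, and move the resulting strands into tubes.
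\end{proof}

Let $\mathcal M\subset\Z^E$ be the finite set that consists of the vectors $-2\delta_e$ for all edges, $\pm(\delta_e-\delta_{e'}-\delta_{e''})$ for all faces, and $\pi_i-\pi_j$ for all tetrahedra.

\begin{definition}
A \emph{weight} is a non-zero vector $w\in\R_{\geq0}^E$. Its \emph{type} is the list of the signs (negative, zero or positive) of $\langle w,d\rangle$ for $d\in\mathcal M$. The weight is \emph{normal} if it satisfies the triangle inequalities in every face and if, in every tetrahedron, the maximum of the three numbers $\langle w,\pi_i\rangle$ is attained at least twice.
\end{definition}

There are finitely many types. The type of a weight determines its support and whether it is normal. Since a type is defined by homogeneous rational equations and strict inequalities, every type contains a weight in $(2\N)^E$.

\begin{lemma}\label{lem:nonnormal}
Let $w$ be a weight that is not normal. There is a set $\mathcal D\subseteq\mathcal M$, with $\langle w,d\rangle<0$ for all $d\in\mathcal D$, such that $N_c\subseteq\sum_{d\in\mathcal D}N_{c+d}$ whenever $c_e\geq1$ for all $e$ in the support of $w$.
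\end{lemma}

\begin{proof}
If $w_e>w_{e'}+w_{e''}$ in some face, then $w_e>0$ and Lemma \ref{lem:moves}(1) applies.

Otherwise the triangle inequalities hold. Then some tetrahedron, with vertices labeled $0,1,2,3$, has $w_{01}+w_{23}$ strictly larger than the other two sums. If $w_{23}=0$, then
$$w_{01}\leq w_{02}+w_{12}\leq w_{02}+w_{13},$$
which is a contradiction. So $w_{23}>0$, and likewise $w_{01}>0$. Now Lemma \ref{lem:moves}(2) applies.
\end{proof}

\section{The relation attached to a normal weight}\label{sec:normal}

Throughout this section $u\in(2\N)^E$ is a fixed normal weight.

\subsection{Normal coordinates}

Suppose that a side $\mathfrak s$ joins the edges $e'$ and $e''$ of a face whose third edge is $e$. Its \emph{weight} is
$$r(\mathfrak s)=\tfrac12(u_{e'}+u_{e''}-u_e)\in\N.$$
The two sides $\mathfrak s,\mathfrak s'$ of a face that touch a given edge $e$ satisfy
\begin{equation}\label{eq:corners}
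r(\mathfrak s)+r(\mathfrak s')=u_e.
\end{equation}
By (T2), the two sides that bound $\Omega_j$ have the same weight. We call it $a_j$, and we put $a=(a_1,\dots,a_n)$.

Label the vertices of each tetrahedron $\Delta$ by $0,1,2,3$ so that
$$u_{01}+u_{23}=u_{03}+u_{12}\geq u_{02}+u_{13},$$
and put $q_\Delta=\frac12(u_{01}+u_{23}-u_{02}-u_{13})\in\N$. Call $01,23$ the \emph{sources} of $\Delta$, and $03,12$ its \emph{targets}. In each triangle of $\Delta$, exactly one side joins a source to a target, and we call it \emph{heavy}. The displayed equality shows that the other two sides have the same weight $t\geq0$, and that the heavy side has weight $t+q_\Delta$. In particular, if $q_\Delta>0$ then the sources and targets lie in the support of $u$, by \eqref{eq:corners}.

The numbers $t$ and $q_\Delta$ count the triangles and quadrilaterals of the normal surface with edge weights $u$. This surface has $a_j$ boundary curves along $\Omega_j$. We will only need these numbers, and not the surface itself.

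Let $Q=\sum_\Delta q_\Delta$. Let $\mathcal D_u$ be the finite set of all sums
$$d_1+\dots+d_i+d,\qquad 0\leq i\leq Q,$$
of elements of $\mathcal M$ with $\langle u,d_1\rangle=\dots=\langle u,d_i\rangle=0$ and $\langle u,d\rangle<0$. Every weight $w$ of the same type as $u$ is negative on $\mathcal D_u$. The rest of this section proves the following.

\begin{proposition}\label{prop:relation}
There is an integer $k$ such that
$$b_{2a,\,k+4\langle u,c\rangle}\,N_c\subseteq\sum_{d\in\mathcal D_u}N_{c+d}$$
for every $c\in\N^E$ with $c_e\geq Q+2$ for all $e$ in the support of $u$.
\end{proposition}

\subsection{A homology calculation}

Let $F^\bullet$ be $F$ with the interiors of all the disks $D_v$ removed. Orient the curves $\ell_j$ and the circles $\mu_v=\partial D_v$ as boundary components of $F^\bullet$.

Let $\Delta$ be a tetrahedron with $q_\Delta>0$. For each source or target $e$ of $\Delta$, choose a point of $\partial D_e$ inside the sector belonging to $\Delta$, and call it a \emph{port}. In each triangle of $\Delta$, draw a path $\alpha\subset F^\bullet$ parallel to the heavy side, from the port of the source to the port of the target. The path and the heavy side bound a strip.

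Exchanging the labels $1$ and $3$ exchanges sources and targets. So we may assume that the strip lies to the left of $\alpha$ in the triangle at vertex $0$. The three double transpositions of the labels preserve the orientation of $\Delta$, the pair of sources and the pair of targets. Hence the strip lies to the left of $\alpha$ in all four triangles.

Define a $2$-chain $h$ on $F^\bullet$ as follows. In each triangle its coefficient is $t+q_\Delta$ on the strip, if there is one, and $t$ elsewhere. On $\Omega_j$ its coefficient is $a_j$. Then $h$ has coefficient $r(\mathfrak s)$ on both banks of each side $\mathfrak s$, so that
\begin{equation}\label{eq:dh}
\partial h=\sum_{\Delta}\sum_{\alpha\subset\Delta}q_\Delta\,\alpha+\sum_ja_j\ell_j+\sum_v\kappa_v.
\end{equation}
Here $\kappa_v=h_v\mu_v$ is the $1$-chain on $\partial D_v$ whose coefficient $h_v$ is the step function given by the adjacent coefficient of $h$.

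If $v$ and $\bar v$ are the two ends of $e$, then as step functions on $\partial D_e$ we have
\begin{equation}\label{eq:hsum}
h_v+h_{\bar v}=u_e.
\end{equation}
Indeed, the faces and the ports cut $\partial D_e$ into intervals on which both functions are constant. There is at most one port in each sector, so every interval has an endpoint on a face. At that endpoint, \eqref{eq:hsum} is \eqref{eq:corners}.

From now on, $v$ only ranges over the ends of edges in the support of $u$. By \eqref{eq:hsum}, the support of $h$ touches no other disk. Let $U\subseteq F$ be a thin regular neighborhood of the union of the support of $h$ and these disks $D_v$. Let $U^\circ$ be $U$ with the interiors of the cores $D'_v$ removed.

\begin{lemma}\label{lem:chain}
\begin{enumerate}
\item Each edge occurs equally often as a source and as a target, when the tetrahedron $\Delta$ is counted $q_\Delta$ times.
\item For each $e$ in the support of $u$, let $\rho_e$ be a $1$-chain in $D_e\setminus D'_e$, and let $\rho_v,\rho_{\bar v}$ be its copies at the two ends of $e$. Suppose that
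$$\omega=\sum_\Delta\sum_{\alpha\subset\Delta}q_\Delta\,\alpha+\sum_v\rho_v$$
is a cycle. Then in $H_1(U^\circ,\Z)$ we have
$$[\omega]=\sum_vm_v\mu_v-\sum_ja_j\ell_j$$
for some integers $m_v$ that satisfy $m_v+m_{\bar v}=-u_e$ for each such edge $e$.
\end{enumerate}
\end{lemma}

\begin{proof}
The boundary of \eqref{eq:dh} is zero, and the $0$-chain $\partial\kappa_v$ has total coefficient zero. So as many paths $\alpha$ start on $\partial D_v$ as end there, counted with multiplicity. This is (1).

For (2), equation \eqref{eq:dh} gives
$$\omega-\partial h=\sum_v(\rho_v-\kappa_v)-\sum_ja_j\ell_j.$$
The chains $\rho_v-\kappa_v$ lie in disjoint annuli, so each is a cycle, homologous to some $m_v\mu_v$. Identify the two ends of $e$ with $D_e$. Then $\rho_{\bar v}=\rho_v$ and $\mu_{\bar v}=-\mu_v$. By \eqref{eq:hsum},
$$\kappa_{\bar v}=-h_{\bar v}\mu_v=\kappa_v-u_e\mu_v.$$
Therefore $\rho_{\bar v}-\kappa_{\bar v}$ is homologous to $(m_v+u_e)\mu_v=-(m_v+u_e)\mu_{\bar v}$, as claimed.
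\end{proof}

\subsection{Caps are lower order terms}

For a configuration $p$, let $W_U\subseteq W(p)$ be the sum of the $W_\gamma$ over all arcs $\gamma\subset U$.

\begin{lemma}\label{lem:caps}
Let $\tau$ be a standard tangle of degree $c$ with endpoints $p$, and suppose that $c_e\geq2$ on the support of $u$. Then $[\tau,W_U]\subseteq\sum_{d\in\mathcal D_u}N_{c+d}$.
\end{lemma}

\begin{proof}
Let $U_1\subseteq U$ be the union of the disks $D_v$ and of thin bands along the sides of positive weight. By (T3), each band joins two distinct disks. The surface $U$ is obtained from $U_1$ by adding collars and by filling some boundary circles with disks, and the added parts contain no point of $p$. So every arc in $U$ can be isotoped into $U_1$. By Lemma \ref{lem:short}, it is enough to consider $[\tau,W_\gamma]$ for a short arc $\gamma$.

Suppose that $\gamma\subset D_v$, where $v$ is an end of $e$. Push the cap through the tube along $\gamma\times e$. This removes two strands from the tube, so we land in $N_{c-2\delta_e}$, and $\langle u,-2\delta_e\rangle<0$.

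Suppose now that $\gamma$ crosses the band along a side $\mathfrak s$, which joins the edges $e'$ and $e''$ of a face with third edge $e$. Let $\gamma'$ and $\gamma''$ be the parts of $\gamma$ in the two disks. Consider the union of the disk bounded by the cap, the rectangles $\gamma'\times e'$ and $\gamma''\times e''$, and the part of the face outside the tubes. The three edges are distinct, so this union is an embedded disk whose interior misses the link. An isotopy across it replaces one strand along $e'$ and one along $e''$ by a strand along $e$. We land in $N_{c+d}$ with $d=\delta_e-\delta_{e'}-\delta_{e''}$, and $\langle u,d\rangle=-2r(\mathfrak s)<0$.
\end{proof}

\subsection{The cycle of moves}

\begin{proof}[Proof of Proposition \ref{prop:relation}]
Put $K=Q+2$. For each edge $e$ in the support of $u$, fix $K$ straight strands in $(D_e\setminus D'_e)\times e$, and call them \emph{mobile}. Given $c$ as in the statement, complete them to a standard tangle $\tau$ of degree $c$ by adding strands inside the cores. The added strands never move, and everything we do to the mobile strands is chosen independently of $c$. Let $p$ be the set of endpoints of $\tau$. We write $\equiv$ for equality modulo the $\Sk(F)$-module $\sum_{d\in\mathcal D_u}N_{c+d}$.

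\smallskip
\emph{Step 1: construction of a braid.}
For each tetrahedron $\Delta$, perform the following move $q_\Delta$ times. In the tube of each source, bring a mobile strand to the port, keeping it straight and outside the core. Push these two strands into $\Delta$, while their endpoints travel along the first halves of the four paths $\alpha$. Apply the crossing relation as in Lemma \ref{lem:moves}(2).

One of the two resulting terms is parallel to the targets. Push its strands to the ports of the targets, while their endpoints travel along the second halves of the paths $\alpha$. Then push them into the tubes, where they become mobile strands. This changes the degree by $\delta_{03}+\delta_{12}-\delta_{01}-\delta_{23}$, a vector on which $u$ vanishes.

The other term is parallel to $02$ and $13$. It changes the degree by $\delta_{02}+\delta_{13}-\delta_{01}-\delta_{23}$, a vector on which $u$ takes the value $-2q_\Delta<0$. Fewer than $Q$ moves have been made before this one, so this term is $\equiv0$.

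There are $Q$ moves in total, and each takes at most one strand from a given tube, so we never run out of mobile strands. By Lemma \ref{lem:chain}(1), each tube again contains $K$ mobile strands at the end. Return them to their initial positions, keeping them straight and outside the cores. Using \eqref{eq:isotopy} at each stage, we obtain
\begin{equation}\label{eq:cycle}
[\tau,\xi]\equiv\pm A^{k_1}[\tau,\beta\xi]\qquad\text{for all }\xi\in W(p).
\end{equation}
Here $\beta$ belongs to the framed braid group $\mathcal B$ of $U^\circ$, based at the endpoints of the mobile strands. The sign, the integer $k_1$ and the braid $\beta$ do not depend on $c$.

When a straight strand moves in a tube, its two endpoints follow the same path in $D_e$. So the class of $\beta$ in $H_1(U^\circ,\Z)$ is represented by a cycle $\omega$ as in Lemma \ref{lem:chain}(2).

\smallskip
\emph{Step 2: the action of the braid.}
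By (W1), the group $\mathcal B$ acts on $W(p)/W_U$. For each $v$, let $\Theta_v\in\mathcal B$ move one mobile point of $D_v$ around the core $D'_v$ in the direction of $\mu_v$, with constant framing and enclosing no other mobile point. The core contains $c_e-K$ points of $p$. Thus $\Theta_v$ is a product of $2(c_e-K)$ half twists in $D_v$, all in the same direction. By (W2) it acts on $W(p)/W_U$ by $A^{2\varepsilon(c_e-K)}$, where the sign $\varepsilon=\pm1$ is the same for all $v$.

For each $j$ with $a_j>0$, choose a disk $D_v$ that meets $\Omega_j$. Let $X_j\in\mathcal B$ carry a mobile point of this disk around $\ell_j$, inside $(D_v\setminus D'_v)\cup\Omega_j$, as in Lemma \ref{lem:boundary}. The braids $X_j$ have disjoint supports. So the operators $Y_j=A^{\pm1}X_j$ commute with each other, and they satisfy $Y_j+Y_j^{-1}=\ell_j$.

Every component of $U^\circ$ contains at least $K\geq2$ mobile points. By Lemmas \ref{lem:chain}(2) and \ref{lem:kernel}, we can write
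$$\beta=g\prod_v\Theta_v^{m_v}\prod_jX_j^{-a_j},$$
where $g$ is a product of half twists along arcs in $U^\circ$ and of twists of framings. This factorization takes place in $\mathcal B$, so it does not depend on $c$. By (W2), $g$ acts on $W(p)/W_U$ by a scalar $\pm A^{k_2}$ that does not depend on $c$. Since $m_v+m_{\bar v}=-u_e$, the product of the $\Theta_v^{m_v}$ acts by $A$ to the power
$$-2\varepsilon\sum_eu_e(c_e-K)=-2\varepsilon\langle u,c\rangle+\text{constant}.$$

\smallskip
\emph{Step 3: elimination.}
By Lemma \ref{lem:caps} we have $[\tau,W_U]\equiv0$. Put $Y=\prod_jY_j^{-a_j}$. Then \eqref{eq:cycle} and Step 2 give
$$[\tau,Y\xi]\equiv\theta\,[\tau,\xi]\quad\text{for all }\xi\in W(p),\qquad\text{where }\theta=\pm A^{k_3+2\varepsilon\langle u,c\rangle}$$
and $k_3$ does not depend on $c$. The polynomial
$$\chi(T)=\prod_{s\in\{\pm1\}^n}\left(T-x_1^{s_1a_1}\cdots x_n^{s_na_n}\right)$$
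has coefficients in $\Z[\ell_1,\dots,\ell_n]$, and it only involves those $\ell_j$ with $a_j>0$. Substituting $Y_j$ for $x_j$ shows that $\chi(Y)=0$ on $W(p)$. Hence $\chi(\theta)[\tau,\xi]\equiv0$ for all $\xi$.

Finally, $\chi(\theta)\chi(-\theta)=\pm b_{2a,\,2k_3+4\varepsilon\langle u,c\rangle}$. It follows from Definition \ref{def:b} that $b_{2a,-i}$ is a unit multiple of $b_{2a,i}$ for every integer $i$. So the proposition holds with $k=2\varepsilon k_3$.
\end{proof}

\section{The finiteness theorem}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose first that the complement of $F$ is a union of pairs of pants. Removing balls changes neither $\Sk(M)$ nor $\Sk(F)$, so we can use the triangulation of Section \ref{sec:triang}.

For each type $\sigma$, choose a weight $u_\sigma\in(2\N)^E$ of that type, and let $E_\sigma$ be its support. If $\sigma$ is normal, let $\mathcal D_\sigma=\mathcal D_{u_\sigma}$. Otherwise let $\mathcal D_\sigma$ be the set given by Lemma \ref{lem:nonnormal} for $u_\sigma$. In both cases $\mathcal D_\sigma$ is finite, and every weight of type $\sigma$ is negative on it. Let $\mathcal A$ be the finite set of the vectors $2a$ that come from the normal weights $u_\sigma$.

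Fix $k_0$, and write $N'_c=\mathfrak S^{-1}N_c$. By Lemma \ref{lem:nonnormal} and Proposition \ref{prop:relation}, there is a constant $K_0$ such that, for every type $\sigma$,
\begin{equation}\label{eq:reduce}
N'_c\subseteq\sum_{d\in\mathcal D_\sigma}N'_{c+d}\qquad\text{whenever }c_e\geq K_0\text{ for all }e\in E_\sigma.
\end{equation}
Indeed, for normal $\sigma$ and large $K_0$, the index $k+4\langle u_\sigma,c\rangle$ is at least $k_0$, so the polynomial in the proposition belongs to $\mathfrak S$.

For $w\in\R^E_{\geq0}$ define
$$\phi(w)=\max_\sigma\ \min\Big(\{-\langle w,d\rangle:d\in\mathcal D_\sigma\}\cup\{w_e:e\in E_\sigma\}\Big).$$
This function is continuous and positively homogeneous. It is positive at every $w\neq0$, as one sees by taking for $\sigma$ the type of $w$. By compactness there is $\epsilon_0>0$ such that $\phi(w)\geq\epsilon_0|w|$, where $|\cdot|$ is the Euclidean norm.

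Choose $C$ so that $\epsilon_0C\geq K_0$ and $2\epsilon_0C>|d|^2$ for all $d\in\bigcup_\sigma\mathcal D_\sigma$. Let $c\in\N^E$ with $|c|\geq C$, and let $\sigma$ attain the maximum in $\phi(c)$. Then \eqref{eq:reduce} applies, and for every $d\in\mathcal D_\sigma$ we have
$$|c+d|^2=|c|^2+2\langle c,d\rangle+|d|^2\leq|c|^2-2\epsilon_0|c|+|d|^2<|c|^2.$$
By induction on $|c|^2$, the module $\mathfrak S^{-1}\Sk(M)$ is the sum of the finitely many $N'_c$ with $|c|<C$. Each of these is finitely generated by Lemma \ref{lem:fg}.

It remains to allow annuli in the complement of $F$. Add to $F$ a disk in the interior of such an annulus, which turns the annulus into a pair of pants and does not change $\Sk(F)$. The new boundary curve equals $-A^2-A^{-2}$, so its variable can be set to $-A^2$. If the new exponent $a_0$ is even, then $b_{(a,a_0),k}$ becomes a unit multiple of $b_{a,k-2a_0}\,b_{a,k+2a_0}$. The exponents produced above are even and finite in number, and $k_0$ is arbitrary. So the theorem for the enlarged surface implies the theorem for $F$.
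\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cases}]
For (1), take $F=\partial M$. Then $n=0$ and $b_{a,k}=A^k-1$.

For (2), let $F$ be the union of a regular neighborhood of $\olam$ and the spherical components of $\partial M$. This surface is large, and $\Sk(F)=\Lambda[\olam]$. In the residue field of $\mathfrak p$ the element $A$ has infinite order. Choose $x_j$ in an algebraic closure of this field with $x_j+x_j^{-1}=\ell_j$. Then $b_{a,k}\in\mathfrak p$ if and only if $A^k=x_1^{s_1a_1}\cdots x_n^{s_na_n}$ for some choice of signs $s$. For given $a$ and $s$, this holds for at most one $k$. Since $\mathcal A$ is finite, $\mathfrak S$ is disjoint from $\mathfrak p$ when $k_0$ is large. The result follows from Theorem \ref{thm:main}.
\end{proof}

\section{Proof of corollaries}

We begin with the two corollaries that follow by extension of scalars.

\begin{proof}[Proof of Corollary \ref{cor:closed}]
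The ring $\Lambda$ is a unique factorization domain of dimension two. Its maximal ideals have finite residue fields, so each of them contains some $A^k-1$. Hence $R$ is a unique factorization domain of dimension one, and therefore a principal ideal domain. Now (1) follows from Theorem \ref{thm:cases}(1). If $\zeta\in\C^*$ is not a root of unity, then (1) gives
$$\dim_\C\Sk_\zeta(M)=d+\#\{i:f_i(\zeta)=0\},$$
which proves (2).

If all the $A^k-1$ are invertible in $B$, then $B$ is an $R$-algebra and $\Sk(M,B)$ is finitely generated for every closed $M$. Conversely, suppose that $\Sk(S^1\times S^2,B)$ is finitely generated. By \eqref{eq:HP}, the element $1-A^{2k+4}$ is invertible in $B$ for all large $k$. Each $A^j-1$ divides infinitely many of these elements, so it is invertible too.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:fibers}]
Let $\mathfrak p$ be the kernel of the homomorphism $R[\olam]\to\mathbb K$ given by $A\mapsto\zeta$ and $\lambda_i\mapsto z_i$. The space in question is $\Sk(M,R)_{\mathfrak p}\otimes_{R[\olam]_{\mathfrak p}}\mathbb K$, so Theorem \ref{thm:cases}(2) applies.
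\end{proof}

For the last corollary we need the theorem of Frohman and Gelca \cite{FG00}. Let $\mathcal T_i$ be the quantum torus over $R'$, with basis $(e_v)_{v\in H_1(T_i,\Z)}$ and product $e_ve_{v'}=A^{v\cdot v'}e_{v+v'}$. Their theorem identifies $\Sk(T_i,R')$ with the subalgebra fixed by $e_v\mapsto e_{-v}$. An essential simple closed curve of class $v$ corresponds to $e_v+e_{-v}$. The second step below adapts the Newton polygon argument of \cite[Section 4]{Det21}, and the third step deals with the presence of several tori.

\begin{proof}[Proof of Corollary \ref{cor:tori}]
Put $\mathcal T=\mathcal T_1\otimes\dots\otimes\mathcal T_m$ and $N=\Sk(M,R')$, and let
$$\widetilde N=\mathcal T\otimes_{\Sk(\partial M,R')}N.$$
Since $2$ is invertible, averaging makes $\Sk(\partial M,R')$ a direct summand of $\mathcal T$ as a bimodule. Hence $N\subseteq\widetilde N$.

We choose the curves $\lambda_1,\dots,\lambda_m$ one at a time. Writing $y_j=e_{\lambda_j}$, we require that $\widetilde N$ be finitely generated over
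$$\mathcal R_i=R'[y_1^{\pm1},\dots,y_i^{\pm1}]\otimes\mathcal T_{i+1}\otimes\dots\otimes\mathcal T_m.$$
For $i=0$ this holds by Theorem \ref{thm:cases}(1). The case $i=m$ implies the corollary, because $\mathcal R_m$ is a finite module over the Noetherian ring $R'[\lambda_1,\dots,\lambda_m]$.

Assume that the property holds for $i-1$. Put
$$Z=R'[y_1^{\pm1},\dots,y_{i-1}^{\pm1}],\qquad\mathcal C=Z\otimes\mathcal T_{i+1}\otimes\dots\otimes\mathcal T_m.$$
Then $\mathcal R_{i-1}=\mathcal C\otimes\mathcal T_i$, and $Z$ is central in this ring. Call an element of $Z$ \emph{monic} if its leading coefficient for the lexicographic order is a unit of $R'$. Let $G$ be the group generated by the monomials $e_v$ of $\mathcal T_1,\dots,\mathcal T_{i-1}$. Conjugation by an element of $G$ multiplies each monomial of $Z$ by a power of $A$, and it fixes $\mathcal T_i,\dots,\mathcal T_m$. Choose curves $\mathsf l,\mathsf m$ that form a basis of $H_1(T_i,\Z)$. Order this group lexicographically, comparing $\mathsf l$-coordinates first.

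\smallskip
\emph{Step 1: annihilators with monic leading coefficient.}
Let $F$ be the union of $T_{i+1},\dots,T_m$ and of annuli around $\lambda_1,\dots,\lambda_{i-1},\mathsf m$. This surface is large. The ring $\Sk(F,R')$ is a bimodule direct summand of the Noetherian ring $\mathcal C[e_{\mathsf m}^{\pm1}]$, so it is Noetherian. By Theorem \ref{thm:main} with $k_0=1$, the module $\mathfrak S^{-1}N$ is then Noetherian over $\mathfrak S^{-1}\Sk(F,R')$.

Given $\xi\in N$, the submodules generated by $\xi,\mathsf l\xi,\dots,\mathsf l^j\xi$ therefore stabilize. After clearing denominators, we find that $\xi$ is killed by an element
$$\Pi=b\,\mathsf l^{\,d}-\sum_{j<d}s_j\mathsf l^{\,j},\qquad b\in\mathfrak S,\quad s_j\in\Sk(F,R').$$
Write $\Pi=\sum_v\Pi_ve_v$, with $v\in H_1(T_i,\Z)$ and $\Pi_v\in\mathcal C$. Then $\Pi_{-v}=\Pi_v$.

Up to a power of $A$, the coefficient at the largest $v$ in the support of $\Pi$ is the leading coefficient of $b$ as a Laurent polynomial in $e_{\mathsf m}$ over $Z$. Now $b$ is a product of factors of the form $A^k-(\text{monomial})$ with $k\geq1$. Each such factor either has unit coefficients or is itself the unit $A^k-1$. So this leading coefficient is a monic element of $Z$.

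The module $\widetilde N$ is generated over $\mathcal R_{i-1}$ by the elements $g\xi$ with $g\in G$ and $\xi\in N$. By the induction hypothesis, a finite set $\Xi$ of them suffices. The element $g\xi$ is killed by $g\Pi g^{-1}$. Thus each $\xi\in\Xi$ is killed by some $\Pi^\xi=\sum_v\Pi^\xi_ve_v$, with $\Pi^\xi_{-v}=\Pi^\xi_v$, whose coefficient at the largest element $v_\xi$ of its support is a monic $z_\xi\in Z$.

\smallskip
\emph{Step 2: choice of the curve.}
Define a linear form on $H_1(T_i,\Z)$ by $\psi(\mathsf l)=L$ and $\psi(\mathsf m)=1$. Take the integer $L$ so large that, for each $\xi\in\Xi$, the maximum of $\psi$ on the support of $\Pi^\xi$ is attained only at $v_\xi$. Let $\lambda_i$ be the curve that generates the kernel of $\psi$.

Let $V_j$ be the $\mathcal C$-span of the $e_v\xi$ with $\xi\in\Xi$ and $|\psi(v)|\leq j$. Each $V_j$ is a finitely generated $\mathcal R_i$-module, and their union is $\widetilde N$. So it is enough to show that $V_j=V_{j-1}$ for all large $j$.

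Let $j>\psi(v_\xi)$. If $\psi(v)=j$, the relation $e_{v-v_\xi}\Pi^\xi\xi=0$ gives $z_\xi e_v\xi\in V_{j-1}$. If $\psi(v)=-j$, the relation $e_{v+v_\xi}\Pi^\xi\xi=0$ gives the same conclusion. Hence the monic element $z=\prod_{\xi\in\Xi}z_\xi$ belongs to the ideal
$$I=\{f\in Z:\text{there is }r\geq1\text{ such that }f^rV_j\subseteq V_{j-1}\text{ for all large }j\}.$$

\smallskip
\emph{Step 3: $I$ is the unit ideal.}
Let $g\in G$, and choose $j_0$ with $g^{\pm1}\Xi\subset V_{j_0}$. Since $g$ normalizes $\mathcal C$ and commutes with $\mathcal T_i$, we have $g^{\pm1}V_j\subseteq V_{j+j_0}$ for all $j$. If $f^rV_j\subseteq V_{j-1}$ for all large $j$, then for large $j$ we get
$$(gfg^{-1})^{r(2j_0+1)}V_j\subseteq gf^{r(2j_0+1)}V_{j+j_0}\subseteq gV_{j-j_0-1}\subseteq V_{j-1}.$$
So $I$ is stable under conjugation by $G$.

Choose $g$ so that conjugation by $g$ multiplies the different monomials of $z$ by different powers of $A$. The differences of these powers are units of $R'$. By Lagrange interpolation, each term of $z$ lies in $I$. The leading term is a unit of $Z$, so $1\in I$. Therefore $V_j=V_{j-1}$ for all large $j$, which completes the induction.
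\end{proof}

\end{document}
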